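# Overtwistedness is undecidable in dimensions seven and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 3$ we construct a closed $(2n+1)$-manifold and an explicit family of contact structures on it, all in one homotopy class of almost contact structures, such that no algorithm decides which members of the family are overtwisted. The fundamental group of the manifold is a product of free groups and surface groups. In these dimensions there is therefore no effective criterion for tightness, and no effective classification of contact structures.

## 1. Introduction

A (cooriented) *contact structure* on a manifold of dimension $2n+1$ is a hyperplane field $\xi=\ker\alpha$ with $\alpha\wedge d\alpha^n\neq0$. Its formal counterpart, an *almost contact structure*, is a cooriented hyperplane field with a conformal symplectic structure. Borman, Eliashberg and Murphy [BEM], extending Eliashberg's three-dimensional theorem [El], call a contact structure *overtwisted* if it contains a certain model $2n$-disc, and *tight* otherwise. They proved that on a closed connected manifold each almost contact class contains exactly one overtwisted structure up to isotopy. This leaves two problems: to recognize on which side of the dichotomy a given structure lies, and to classify the tight structures. Their paper ends with the second problem.

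In dimension three much is known about both. Giroux's criterion [Gx] decides tightness near a convex surface. Wand characterized tightness in terms of an arbitrary supporting open book [W1], and proved that Legendrian surgery preserves it [W2]. Colin, Giroux and Honda proved general finiteness theorems [CGH].

In higher dimensions, Casals, Murphy and Presas [CMP] and Huang [Hu] found several geometric conditions equivalent to overtwistedness. Each of them asserts the existence of some object, and none gives a way to rule that object out. Tightness is usually established through symplectic fillings [Ni, MNW] or through non-vanishing of contact homology [AZ, BGMZ]. We show that no general test exists.

Let $F_r$ be the free group on $r$ generators. Fix a finitely presented group $G=F_r/\langle\langle\rho_1,\dots,\rho_m\rangle\rangle$, and a subgroup $H\subset G$ generated by the images of words $h_1,\dots,h_s\in F_r$. In a contact manifold $V$ of dimension at least $7$, a class $x\in\pi_2(V)$ with $c_1(x)=0$ determines a subcritical contact surgery; see Section 2.3. We denote its result by $V(x)$.

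**Theorem 1.1.** *Let $n\ge3$. There are a closed contact $(2n+1)$-manifold $V$ with $\pi_1(V)=G\times\Pi$, where $\Pi$ is a product of $n-2$ surface groups, and classes $S,e\in\pi_2(V)$ on which $c_1$ vanishes, with the following properties. For a word $w\in F_r$ set*
$$(M_w,\xi_w):=V(S+e-w\cdot e).$$

1. *If $w$ represents an element of $H$, then $\xi_w$ is overtwisted.*
2. *If $w$ does not represent an element of $H$, then $\xi_w$ is tight.*
3. *All the $M_w$ can be identified with one manifold $M$ in such a way that all the $\xi_w$ are homotopic as almost contact structures.*

Mihailova [Mi] showed that $F_2\times F_2$ has a finitely generated subgroup with undecidable membership problem. Applying the theorem to this pair gives the following.

**Corollary 1.2.** *For every $n\geq3$ there is a closed $(2n+1)$-manifold $M$ with $\pi_1(M)=F_2\times F_2\times\Pi$, carrying formally homotopic contact structures $\xi_w$ as above, such that:*

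- *(a) no algorithm decides, given $w$, whether $\xi_w$ is tight;*
- *(b) no algorithm decides, given $w$, whether $\xi_w$ is isotopic to the structure $\xi_1$ of the empty word;*
- *(c) the words $w$ for which $\xi_w$ is tight cannot be listed by an algorithm. In particular, if ZFC is consistent, then some $\xi_w$ is tight but cannot be proved tight in ZFC.*

The input of these decision problems is a surgery description on one fixed contact manifold. The same conclusions hold for any other encoding into which such descriptions can be effectively converted. Note that $\pi_1(M)$ is linear and has solvable word problem.

The closest earlier results are due to Seidel [S2] and McLean [Mc]. They showed that isomorphism is undecidable for Liouville manifolds, and for contact spheres of large dimension. The contact structures in their families are all fillable, and hence all tight. Our examples are of a different nature: every $\xi_w$ has vanishing contact homology (Proposition 6.1).

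The construction combines three known ideas. The first is the observation of Kronheimer and Seidel [S1] that the square of a four-dimensional Dehn twist becomes symplectically trivial after a small change of the symplectic class. The second is Niederkrüger and Presas's use of branched covers to enlarge neighborhoods of contact submanifolds [NP]. The third is the persistence of weak fillability under Bourgeois's construction and under branched covers [MNW, Gi]. From these we build a contact manifold with a $2$-sphere $S$. It is weakly fillable as long as $S$ can be given non-zero symplectic area, and it becomes overtwisted once $S$ is null-homotopic.

Theorem 1.1 does not cover dimension five or simply connected manifolds, and our method does not reach these cases; see Section 6.

**Plan of the paper.** Section 2 collects the tools. In Section 3 we formulate the main construction, Proposition 3.1, and deduce from it Theorem 1.1 and Corollary 1.2. The proposition is proved in two steps: Section 4 builds a five-dimensional model, and Section 5 raises its dimension. Section 6 contains further comments.

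## 2. Basic notions

### 2.1 Notation and conventions

Contact manifolds are oriented by $\alpha\wedge d\alpha^n$. We write $D(R)$ for the closed disc of radius $R$ in $\mathbb C$, with polar coordinates $(r,\theta)$. The positive Dehn twist of $T^*S^2$ is denoted by $\tau$, and $\mathrm{OB}(F,\phi)$ is the contact open book with page $F$ and monodromy $\phi$.

**Theorem 2.1** ([CMP]).

- *(a) $\mathrm{OB}(T^*S^2,\tau^{-1})$ is overtwisted.*
- *(b) If $(Q,\ker\alpha)$ is closed and overtwisted, then $(Q\times D(R),\ker(\alpha+r^2d\theta))$ is overtwisted for all sufficiently large $R$.*

### 2.2 Weak fillings

Following [MNW], a closed $2$-form $\omega$ on a contact manifold $(Q^{2n+1},\ker\alpha)$ *dominates* the contact structure if
$$\alpha\wedge(\omega+t\,d\alpha)^n>0\qquad\text{for all }t\ge0 .$$
On a closed manifold, every closed $2$-form sufficiently $C^0$-close to $d\alpha$ is dominating. A *weak filling* of $Q$ is a compact symplectic manifold $(Z,\omega)$ with oriented boundary $Q$ such that $\omega|_Q$ is dominating.

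**Theorem 2.2** ([Ni], [MNW], [BEM]). *A closed contact manifold with a weak filling whose first Chern class vanishes on $\pi_2$ is tight.*

Indeed, such a filling is semipositive. By [MNW], the boundary of a semipositive weak filling contains no plastikstufe on which $\omega$ is exact. By [BEM], every overtwisted manifold contains a plastikstufe inside a ball.

**Lemma 2.3.** *Let $(Z,\omega)$ be a weak filling of $Q$, and let $(C,\lambda)$ be a Liouville cobordism from $Q$ to $Q'$. Suppose that $u\in H^2(C;\mathbb R)$ restricts to $[\omega|_Q]$. Then $Z\cup C$ is a weak filling of $Q'$, with symplectic class $u$ on $C$. Its almost complex structure is homotopic to the one obtained by gluing.*

*Proof.* Let $\alpha=\lambda|_Q$. Represent $u$ by a closed form $\Omega$ that is pulled back from a form $\Omega_Q$ on $Q$ near the negative boundary. By the collar lemma of [MNW], one can attach a cylindrical end to $Z$ on which the symplectic form is $\Omega_Q+d(t\alpha)$ for all large $t$. For large $T$ the form $\Omega+T\,d\lambda$ is symplectic on $C$ and dominating on $Q'$. It matches the cylindrical end along $t=T$. $\square$

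### 2.3 Surgery along homotopy classes

Contact surgery along an isotropic sphere with trivialized conformal symplectic normal bundle means passing to the positive boundary of the corresponding Weinstein handle attachment [CE].

**Lemma 2.4.** *Let $Q$ be a connected contact manifold of dimension $2n+1\ge7$, and let $x_1,\dots,x_k\in\pi_2(Q)$ be classes on which $c_1$ vanishes.*

- *(a) These classes are represented by disjoint isotropic spheres with trivial conformal symplectic normal bundles. The spheres can be chosen $C^0$-close to any given representatives.*
- *(b) Up to contactomorphism, the result $Q(x_1,\dots,x_k)$ of surgery along them depends only on the classes.*
- *(c) Suppose that a diffeomorphism of $Q$ preserves the almost contact homotopy class and takes each $x_i$ to $x_i'$. Then there is a diffeomorphism $Q(x_1,\dots,x_k)\to Q(x_1',\dots,x_k')$ matching the almost contact homotopy classes.*

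*Proof.* Maps of a union of $2$-spheres to $Q$ can be approximated by embeddings, and homotopic embeddings are isotopic.

Given an embedding, the formal isotropic structures on it are the sections of a bundle whose fiber is the homotopy fiber of the inclusion of Stiefel manifolds $V_2(\mathbb C^n)\to V_2(\mathbb R^{2n+1})$. For $n\ge3$ the first manifold is $2$-connected and the second is $4$-connected. The fiber is thus $2$-connected, so a section exists and is unique up to homotopy. Gromov's $h$-principle for subcritical isotropic embeddings [CE, Chapter 7] now gives isotropic representatives, unique up to isotropic isotopy.

The conformal symplectic normal bundle of the $i$-th sphere has first Chern class $c_1(x_i)=0$, so it is trivial. Its trivialization is unique up to homotopy because $\pi_2(U(n-2))=0$. This proves (a) and (b).

For (c), the smooth framing of a $2$-sphere is also unique, so the diffeomorphism extends, after an isotopy, to the traces of the surgeries. An almost complex structure extends over a $3$-handle in at most one way up to homotopy, because $\pi_3(SO(2n+2)/U(n+1))=0$. $\square$

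### 2.4 Fibered contact structures

Let $(Q,\xi=\ker\alpha)$ be a closed contact manifold and $\Sigma$ a closed oriented surface with area form $\sigma$. A contact structure $\eta$ on $Q\times\Sigma$ is *fibered* if it induces $\xi$ on every fiber $Q\times\{z\}$ and induces the product orientation. Thus $\eta=\ker\tilde\alpha$, where $\tilde\alpha$ restricts to $\alpha$ on each fiber.

Let $\mathcal H$ be the $d\tilde\alpha$-orthogonal complement of $\xi$ in $\eta$. It projects isomorphically to $T\Sigma$, and $d\tilde\alpha|_{\mathcal H}$ is a positive multiple of $\sigma$. If a vector field $v$ is tangent to $\mathcal H$, then $L_v\tilde\alpha=\iota_vd\tilde\alpha$ vanishes on $\xi$. Hence parallel transport along $\mathcal H$ acts on the fibers by contactomorphisms; see [Le]. Deforming $\mathcal H$ linearly to $T\Sigma$ shows that $\eta$ is homotopic to $\xi\oplus T\Sigma$ as an almost contact structure.

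**Lemma 2.5.** *If $(Z,\omega)$ is a weak filling of $Q$ and $\eta$ is fibered, then $(Z\times\Sigma,\omega+K\sigma)$ is a weak filling of $(Q\times\Sigma,\eta)$ for all large $K$.*

*Proof.* Write $\omega+K\sigma+t\,d\tilde\alpha$ in block form on $\eta=\xi\oplus\mathcal H$. The first diagonal block is $A_t=(\omega+t\,d\alpha)|_\xi$. It has positive Pfaffian, and $A_t^{-1}$ is bounded uniformly for $t\geq0$. The off-diagonal block comes from $\omega$ alone, so it is independent of $t$ and $K$. The Pfaffian of the whole form is therefore $\operatorname{Pf}(A_t)$ times
$$(K\sigma+t\,d\tilde\alpha)|_{\mathcal H}+O(1),$$
with an error bounded independently of $t$ and $K$. This is positive for all $t\ge0$ once $K$ is large. $\square$

## 3. Proof of Theorem 1.1 and Corollary 1.2

### 3.1 The model

Let $W$ be the boundary connected sum of two copies of $S^2\times D^4$ and $r$ copies of $S^1\times D^5$, and set $Y=\partial W$. Then $\pi_1(Y)=F_r$, and $\pi_2(Y)$ is the free $\mathbb Z[F_r]$-module on the two spheres $S^2\times\mathrm{pt}$. We call these spheres $S$ and $e$.

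Fix a map from $Y$ to the wedge of $r$ circles that induces the identity of $F_r$ and sends both $S^2\times S^3$ summands to the vertex. Each covering graph $\Gamma$ of the wedge pulls back to a covering $Y_\Gamma\to Y$. The lifts $S_v,e_v$ of $S,e$, indexed by the vertices $v$ of $\Gamma$, form a basis of $H_2(Y_\Gamma)$.

The following proposition is proved in Sections 4 and 5.

**Proposition 3.1.** *For every $n\ge3$ there are a contact structure $\xi$ on $Y$, a product $B$ of $n-2$ closed surfaces of positive genus, and a contact structure $\eta$ on $N=Y\times B$ with the following properties.*

- *(a) $c_1(\xi)=0$, and $\eta$ is homotopic to $\xi\oplus TB$ as an almost contact structure.*
- *(b) There is a disc $D$ in the last factor of $B$, with preimage $N_D\subset N$, such that $S$ is represented by an isotropic sphere in $N_D$, and surgery along this sphere makes $N_D$ overtwisted.*
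- *(c) Let $\Gamma$ be a finite connected covering graph, and let $u\in H^2(Y_\Gamma;\mathbb R)$ satisfy $u(S_v)\neq0$ for all $v$. Then $Y_\Gamma\times B$, with the pullback of $\eta$, has a weak filling $(Z\times B,\omega)$ whose symplectic class restricts to $u$ on $Y_\Gamma\times\mathrm{pt}$. Its first Chern class is pulled back from $c_1(B)$, and $H^1(Z;\mathbb Z)\to H^1(Y_\Gamma;\mathbb Z)$ is onto.*

### 3.2 Construction of the contact structures

Let $p:N\to B$ be the projection. By Proposition 3.1(a), we can fix a trivialization $\mathfrak t$ of the complex line bundle $\det\eta\otimes p^*(\det TB)^{-1}$. Fix also a closed regular neighborhood $U\subset Y$ of an embedded wedge of $r$ circles that carries $\pi_1(Y)$.

Choose disjoint isotropic circles $c_1,\dots,c_m$ in $(U\times B)\setminus N_D$ representing the relators $\rho_1,\dots,\rho_m$. Trivialize their conformal symplectic normal bundles so that $\mathfrak t$ extends over the corresponding Weinstein $2$-handles. This is possible because changing the trivialization changes the obstruction by an arbitrary integer. Let $N_1$ be the result of surgery along these circles.

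Next, represent the classes
$$y_l=e-h_l\cdot e,\qquad l=1,\dots,s,$$
by disjoint isotropic spheres in $N\setminus N_D$ that miss the circles. Set
$$V=N_1(y_1,\dots,y_s).$$
Then $\pi_1(V)=G\times\Pi$ with $\Pi=\pi_1(B)$.

By general position, classes in $\pi_2(N)$ are represented away from the surgery regions, and so define classes in $\pi_2(V)$. We keep the same names for them. Put
$$x_w=S+e-w\cdot e,\qquad M_w=V(x_w).$$
By Lemma 2.4, $M_w$ is obtained from $N$ by simultaneous surgeries, in disjoint neighborhoods, along the circles $c_i$ and along spheres representing the $y_l$ and $x_w$.

### 3.3 The overtwisted case

The group $F_r$ acts on $\pi_2(V)$ through $G$, and $h_l\cdot e=e$ in $\pi_2(V)$ for every $l$. Thus $H$ fixes $e$.

If $w$ represents an element of $H$, it follows that $x_w=S$ in $\pi_2(V)$. By Lemma 2.4(b), $M_w$ is contactomorphic to $V(S)$. The region $N_D$ was not touched in the construction of $V$, so $V(S)$ is overtwisted by Proposition 3.1(b). This proves part (1).

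### 3.4 The tight case

Suppose that $w$ does not represent an element of $H$, and assume for contradiction that $M_w$ contains an overtwisted disc.

*Step 1: passing to an infinite covering.* Let $\Gamma_G$ be the Cayley graph of $G$, and put $\widetilde N=Y_{\Gamma_G}\times B$. Every circle $c_i$ and every surgery sphere lifts to a family of disjoint copies in $\widetilde N$, indexed by $g\in G$. The lifts of the spheres have the homology classes
$$e_g-e_{gh_l}\qquad\text{and}\qquad S_g+e_g-e_{gw}.\tag{3.1}$$
Surgery along all the lifts produces a covering $\widetilde M_w\to M_w$. The overtwisted disc has a simply connected neighborhood, so it lifts to $\widetilde M_w$.

*Step 2: passing to a finite covering.* A compact neighborhood of the lifted disc meets the surgery regions of only a finite set $\mathcal S$ of lifts. The disc is therefore already present after surgery on $\widetilde N$ along $\mathcal S$ alone.

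For a finite connected subgraph $\Gamma_0\subset\Gamma_G$, let $P\subset\widetilde N$ be its preimage. Choose $\Gamma_0$ so large that the interior of $P$ contains:

- the part of the neighborhood of the disc that lies in $\widetilde N$;
- the surgery neighborhoods of all members of $\mathcal S$;
- chains realizing the identities (3.1) for the spheres in $\mathcal S$.

The edges of $\Gamma_0$ labeled by a given generator define a partial injection of its vertex set. Extend each of these partial injections to a permutation, as in the proof of M. Hall's theorem [St]. This enlarges $\Gamma_0$ to a finite connected covering graph $\Gamma$ with the same vertices.

The region $P$ then embeds into the closed contact manifold $N'=Y_\Gamma\times B$, and the identities (3.1) for the spheres in $\mathcal S$ hold in $H_2(N')$. Let $M'$ be the result of surgery on $N'$ along $\mathcal S$. It is a closed contact manifold containing an overtwisted disc.

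*Step 3: filling $M'$.* Choose an injective function $f:G/H\to\mathbb R$. The vertices of $\Gamma$ are elements $g\in G$, so we can define $u\in H^2(Y_\Gamma;\mathbb R)$ by
$$u(e_g)=f(gH),\qquad u(S_g)=f(gwH)-f(gH).$$
Since $w\notin H$, we have $u(S_g)\neq0$ for every vertex $g$. Proposition 3.1(c) gives a weak filling $(Z\times B,\omega)$ of $N'$ whose class restricts to $u$.

By the choice of $u$, the class $[\omega]$ vanishes on each class (3.1) that occurs in $\mathcal S$. It therefore extends over the Weinstein $3$-handles attached along these spheres. There is no obstruction to extending it over the $2$-handles. By Lemma 2.3, $M'$ has a weak filling $Z'$, obtained from $Z\times B$ by attaching the handles corresponding to $\mathcal S$.

*Step 4: the first Chern class.* All attaching circles and spheres are null-homotopic in $B$, so the projection to $B$ extends to a map $p:Z'\to B$. Consider the line bundle $\det TZ'\otimes p^*(\det TB)^{-1}$.

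This bundle is trivial over $Z\times B$. The map $H^1(Z\times B;\mathbb Z)\to H^1(N';\mathbb Z)$ is onto, so we can choose a trivialization that restricts to the lift of $\mathfrak t$. It extends over the $2$-handles by the choice of framings, and over the $3$-handles because $\pi_2(S^1)=0$.

Hence $c_1(Z')=p^*c_1(B)$. This class vanishes on $\pi_2(Z')$ because $B$ is aspherical. By Theorem 2.2, $M'$ is tight, contradicting Step 2. This proves part (2).

### 3.5 Identification of the manifolds

We first construct a diffeomorphism $\psi$ of $Y$ that is the identity on $U$ and satisfies
$$\psi_*e=e,\qquad\psi_*S=S+e-w\cdot e .$$

Write $W=W'\cup\mathfrak h$, where $\mathfrak h$ is the trivially attached $2$-handle that creates $S$. We may assume that $U$ lies in $\partial W'$, away from $\mathfrak h$. For $g\in F_r$, isotope the attaching circle of $\mathfrak h$ in $\partial W'$ along an arc representing $g$, across a sphere representing $\pm e$, and back to its original position. The sphere has trivial normal bundle, so the framing also returns to itself.

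This handle slide defines a diffeomorphism of $W$ that fixes $e$ and sends $S$ to $S\pm g\cdot e$. On $Y$ it is supported near a $2$-complex. By general position we can take this complex disjoint from $U$. Composing two such slides gives $\psi$.

Next we check that $\psi^*\xi$ is homotopic to $\xi$ relative to $U$ as an almost contact structure. The space $SO(5)/U(2)=\mathbb CP^3$ has $\pi_2=\mathbb Z$ as its only non-trivial homotopy group in degrees at most $5$. The only obstruction thus lies in
$$H^2(Y,U;\mathbb Z)\cong H^2(Y;\mathbb Z),$$
and twice this obstruction is $c_1(\psi^*\xi)-c_1(\xi)=0$. The group is torsion free, so the obstruction vanishes.

Now put $\Psi=\psi\times\mathrm{id}_B$. Fix a homotopy $\eta_t$ from $\eta$ to $\xi\oplus TB$. Concatenate $\eta_t$, the homotopy just obtained, and the reverse of $\Psi^*\eta_t$. This joins $\eta$ to $\Psi^*\eta$. Over $U\times B$ it is a path followed by its reverse, so we can make it constant near the circles $c_i$.

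Consequently $\Psi$ extends to a diffeomorphism of $N_1$ that preserves the almost contact homotopy class. It fixes each $y_l$ and takes $S$ to $x_w$. By Lemma 2.4(c), $M_w=N_1(y_1,\dots,y_s,x_w)$ is identified with $M:=N_1(y_1,\dots,y_s,S)$, compatibly with the almost contact homotopy classes. This proves part (3), and with it Theorem 1.1. $\square$

### 3.6 Proof of Corollary 1.2

Take $G=F_2\times F_2$ and let $H$ be Mihailova's subgroup. Part (a) is immediate from Theorem 1.1.

The structure $\xi_1$ is overtwisted. By Theorem 1.1(3) and the uniqueness theorem of [BEM], $\xi_w$ is isotopic to $\xi_1$ exactly when $\xi_w$ is overtwisted. This gives (b).

The words representing elements of $H$ can be listed by an algorithm. If the remaining words could be listed too, membership would be decidable. This gives the first assertion of (c).

Finally, the words $w$ for which ZFC proves that $\xi_w$ is tight can be listed. If ZFC is consistent, none of them represents an element of $H$: such membership is certified by a finite computation, and Theorem 1.1(1) would then prove $\xi_w$ overtwisted. So this list consists of tight structures, and it must omit some of them. $\square$

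## 4. The five-dimensional model

### 4.1 The squared negative Dehn twist

Open books with left-handed twists as monodromy are a known source of non-fillable contact manifolds [CDvK]. The next proposition shows that one of them has weak fillings, provided the symplectic form is allowed to be non-zero on a particular sphere.

**Proposition 4.1.** *Let $Y_-=\mathrm{OB}(T^*S^2,\tau^{-2})$, and let $L\subset Y_-$ be the Legendrian sphere given by the zero section of a page.*

- *(a) Legendrian surgery along $L$ gives an overtwisted manifold.*
- *(b) For every real $c\neq0$, the manifold $Y_-$ has a weak filling $(Z,\omega)$ with $\int_L\omega=c$ and $c_1(Z)=0$. Here $Z$ is diffeomorphic to $S^2\times D^4$, and $L$ generates $H_2(Z)$.*

*Proof.* Legendrian surgery along $L$ composes the monodromy with $\tau$; see [vK]. Thus (a) follows from Theorem 2.1(a).

For (b) we use the deformation from [S1]. Let $\lambda$ be the canonical $1$-form on $T^*S^2$, and let $\sigma_0$ be the pullback of the standard area form of $S^2$. Put
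$$\omega_s=d\lambda+s\,\sigma_0,\qquad \mu_s=\sqrt{|p|^2+s^2},$$
where $|p|$ is the length of a covector.

The function $\mu_s$ is the norm of the moment map of the $SO(3)$-action on $(T^*S^2,\omega_s)$. Wherever $\mu_s\neq0$, it generates a circle action $R^s_\theta$ of period $2\pi$, which rotates each point about the axis given by the moment map. We use the convention $\iota_X\omega_s=-d\mu_s$ for the generator $X$.

For $s\neq0$ this action is defined on all of $T^*S^2$. For $s=0$ it is the normalized geodesic flow, defined off the zero section. Away from the zero section it depends smoothly on $s$, including at $s=0$.

Choose a smooth function $g:[0,3]\to[0,\infty)$ such that:

- $g(\mu)=5+\mu$ on $[0,1]$;
- $0\le g'\le1$ on $[0,2]$, and $g$ is constant on $[3/2,2]$;
- $g'\le0$ on $[2,3]$, with $g>0$ on $[0,3)$, $g(3)=0$ and $g'(3)<0$.

Then $g-\mu g'>0$ everywhere. For $0<|s|\le1/2$ consider the compact domain
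$$Z_s=\{(x,z)\in T^*S^2\times\mathbb C:\ \mu_s(x)\le3,\ |z|^2\le g(\mu_s(x))\},$$
with the symplectic form $\omega_s+d(r^2d\theta)$. It is diffeomorphic to $S^2\times D^4$ and has $c_1=0$.

We describe $\partial Z_s$ in a way that still makes sense at $s=0$. For $|s|\le 1/2$, let $Y_s$ be the union of the two pieces
$$I=\{|p|<\tfrac12\}\times S^1,\qquad O_s=\{(x,z):\ \mu_s(x)\le 3,\ |z|^2=g(\mu_s(x)),\ |p|>\tfrac14\},$$
glued over $\{\frac14<|p|<\frac12\}$ by the map
$$\Phi_s(x,\theta)=\Big(R^s_{-\theta}(x),\ \sqrt{g(\mu_s(x))}\,e^{i\theta}\Big).$$
The $Y_s$ form a smooth family of closed manifolds. For $s\neq0$ the map $\Phi_s$ is defined on all of $I$, and identifies $Y_s$ with $\partial Z_s$.

On $I$ we have $g(\mu_s)=5+\mu_s$, so
$$\Phi_s^*\big(\omega_s+d(r^2d\theta)\big)=\omega_s-d\mu_s\wedge d\theta+d\mu_s\wedge d\theta=\omega_s .$$
The forms $\omega_s$ on $I$ and $\omega_s+d(r^2d\theta)$ on $O_s$ therefore glue to a closed $2$-form $\Omega_s$ on $Y_s$. It depends smoothly on $s$, including at $s=0$.

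For $s=0$ we have $\Omega_0=d\alpha$, where
$$\alpha=\lambda+5\,d\theta\ \text{ on }I,\qquad \alpha=\lambda+r^2d\theta\ \text{ on }O_0 .$$
These two formulas agree on the overlap because $\Phi_0^*\lambda=\lambda-\mu_0\,d\theta$. The form $\alpha$ is clearly contact on $I$. It is contact on $O_0$ because $g-\mu g'>0$ says that the Liouville field is outwardly transverse to $O_0$.

The contact structure $\ker\alpha$ is supported by the open book with binding $\{z=0\}$ and pages $\{\theta=\mathrm{const}\}$. Off the zero section, the return map of the Reeb flow is $R^0_{-2\pi g'(\mu_0)}$. Its rotation angle is $-2\pi$ near the zero section and rises to $0$ on the region where $g$ is constant. Beyond that region we have the standard neighborhood of the binding. The monodromy is therefore $\tau^{-2}$. Hence $(Y_0,\ker\alpha)=Y_-$, and $L$ is the zero section in $I$ at a fixed value of $\theta$.

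Trivialize the family $Y_s$. For small $s\neq0$ the form $\Omega_s$ is $C^0$-close to $d\alpha$, and hence dominates $\ker\alpha$. The boundary orientation of $Z_s$ agrees with the contact orientation, as one sees on $O_s$. Thus $Z_s$ is a weak filling of $Y_-$, with $\int_L\Omega_s=4\pi s$. Choosing the sign of $s$ and rescaling the form gives any $c\ne0$. $\square$

### 4.2 Adding handles

Attach to $Y_-\times[0,1]$, away from $L$, a collection of $r$ Weinstein $1$-handles. Attach also one Weinstein $2$-handle along a small isotropic unknot, framed so that $c_1$ vanishes. Call the resulting cobordism $C$.

By Proposition 4.1(b), $Y_-\cong S^2\times S^3$. We can thus identify the positive boundary of $C$ with $Y$, so that $L$ represents $S$ and the new $2$-handle creates $e$. Let $\xi$ be the resulting contact structure on $Y$. It has $c_1(\xi)=0$.

**Proposition 4.2.**

- *(a) Legendrian surgery on $(Y,\xi)$ along $L$ gives an overtwisted manifold.*
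- *(b) Let $\Gamma$ be a finite connected covering graph, and let $u\in H^2(Y_\Gamma;\mathbb R)$ satisfy $u(S_v)\neq0$ for all $v$. Then $Y_\Gamma$ has a weak filling $Z$ whose class restricts to $u$. Moreover $c_1(Z)=0$, and $H^1(Z;\mathbb Z)\to H^1(Y_\Gamma;\mathbb Z)$ is onto.*

*Proof.* All the handles can be attached inside one small Darboux ball. We choose this ball away from the surgery region of $L$ and from an overtwisted disc given by Proposition 4.1(a). This proves (a).

For (b), the covering $Y_\Gamma\to Y$ extends to a covering $C_\Gamma\to C$. The negative boundary of $C_\Gamma$ consists of one copy of $Y_-$ for each vertex $v$. The classes $S_v,e_v$ form a basis of $H_2(C_\Gamma)$, so $u$ extends to $C_\Gamma$.

Fill the $v$-th copy of $Y_-$ by Proposition 4.1(b) with $c=u(S_v)$, and apply Lemma 2.3. The resulting filling $Z$ has $c_1=0$ on the basis $S_v,e_v$, and $H^2(Z;\mathbb Z)$ is torsion free, so $c_1(Z)=0$. It is a $6$-dimensional handlebody with handles of index at most $2$, so restriction to the boundary is an isomorphism on $H^1$. $\square$

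## 5. Raising the dimension

### 5.1 Fibers with large neighborhoods

**Proposition 5.1.** *Let $(Q,\ker\alpha)$ be a closed contact manifold and let $R>0$. There are a closed surface $\Sigma$ of positive genus, a fibered contact structure on $Q\times\Sigma$, and a disc $D(R)\subset\Sigma$ over which this structure is $\ker(\alpha+r^2d\theta)$.*

*Proof.* Bourgeois [Bo] constructed a contact form $\alpha_0+\varphi_1dx_1+\varphi_2dx_2$ on $Q\times T^2$, where $\ker\alpha_0=\ker\alpha$ and $\varphi_1,\varphi_2$ are functions on $Q$. For a suitable orientation of $T^2$, it defines a fibered contact structure.

Choose two disjoint coordinate discs in $T^2$. In each of them, let $\psi_z:Q\to Q$ be parallel transport along the segment from the center to $z$. Take a cut-off function $\chi$ equal to $1$ near the center and to $0$ near the boundary of the disc. Pull the contact structure back by
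$$(q,z)\mapsto(\psi_{\chi(z)z}(q),z).$$
The new structure is still fibered, and near each center it is tangent to the radial lines. For $r\le\varepsilon$ it is therefore defined by a form
$$\alpha+\rho(q,r,\theta)\,d\theta,\qquad\rho|_{r=0}=0 .$$
For $r>0$, a form of this type is contact with the product orientation exactly when $\partial_r\rho>0$. In particular, $\rho>0$ for $r>0$.

Let $\Sigma\to T^2$ be a $k$-fold cyclic covering, totally branched over the two centers, and given near them by $(r,\theta)\mapsto(r,k\theta)$. Away from the two branch fibers, the pullback is a fibered contact structure. Near those fibers it is defined by
$$\alpha+k\rho(q,r,k\theta)\,d\theta .$$
Choose $k$ so large that $k\rho>R^2$ for $\varepsilon/2\le r\le\varepsilon$. We can then replace $k\rho(q,r,k\theta)$ by a function $\hat\rho$ such that:

- $\partial_r\hat\rho>0$ for $r>0$;
- $\hat\rho$ agrees with the original function near $r=\varepsilon$;
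- $\hat\rho=R^2(4r/\varepsilon)^2$ for $r\le\varepsilon/4$.

Doing this at both branch points gives a smooth fibered contact structure on $Q\times\Sigma$. After rescaling $r$, either of the discs $\{r\le\varepsilon/4\}$ is the required $D(R)$. $\square$

### 5.2 Surgery in a fiber

Let $L\subset(Q,\ker\alpha)$ be a framed isotropic sphere. Attach a Weinstein handle $\mathcal A$ to the lower half of the symplectization of $Q$, along a neighborhood $\nu$ of $L$. Denote the new boundary by $Q(L)$, and the restriction of the Liouville form to it by $\alpha_L$.

**Lemma 5.2.** *Suppose that a contact manifold $N$ contains $(Q\times D(R),\ker(\alpha+r^2d\theta))$. Then surgery on $N$ along $L\times\{0\}$, with the product framing, can be performed inside this region so that the result contains*
$$\big(Q(L)\times D(R/3),\ \ker(\alpha_L+r^2d\theta)\big).$$

*Proof.* Choose a contact form on $N$ that extends $\alpha+r^2d\theta$. The substitution $z'=\sqrt t\,z$ turns the Liouville form $t(\alpha+r^2d\theta)$ on the symplectization into the split form $t\alpha+r'^2d\theta$. We can therefore attach the product $\mathcal A\times D(R/2)$, with the split Liouville form, along $\nu\times D(R/2)\subset N$.

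The new positive boundary has three faces:

- the part of $N$ outside $\nu\times D(R/2)$;
- the positive boundary of $\mathcal A$ times $D(R/2)$;
- the side face $\mathcal A\times\partial D(R/2)$.

The Liouville field is outwardly transverse to all three. We smooth the corners along the side face, away from $\{r\le R/3\}$. The resulting contact manifold contains $Q(L)\times D(R/3)$ with the stated form.

The product of the Weinstein model for $\mathcal A$ with the radial Liouville structure on $\mathbb C$ is the standard Weinstein model of the same index, two dimensions higher. So we have attached a standard handle along $L\times\{0\}$, and only its shape is non-standard. The Liouville flow identifies the boundaries obtained from different shapes. $\square$

### 5.3 Proof of Proposition 3.1

We construct inductively closed contact manifolds $Q_j$ of dimension $2j+1$, for $2\le j\le n$. Each contains a framed isotropic $2$-sphere $L_j$ such that $Q_j(L_j)$ is overtwisted. We start with $Q_2=(Y,\xi)$ and $L_2=L$, using Proposition 4.2(a).

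Given $(Q_j,L_j)$, fix a contact form $\alpha$ on $Q_j$ and a handle along $L_j$. By Theorem 2.1(b), there is $R$ for which
$$\big(Q_j(L_j)\times D(R/3),\ \ker(\alpha_{L_j}+r^2d\theta)\big)$$
is overtwisted. Let $Q_{j+1}=Q_j\times\Sigma_{j+1}$ be given by Proposition 5.1 for this $\alpha$ and $R$, and put $L_{j+1}=L_j\times\{0\}$. By Lemma 5.2, surgery along $L_{j+1}$ makes the part of $Q_{j+1}$ lying over $D(R)$ overtwisted.

Set $N=Q_n$ and $B=\Sigma_3\times\dots\times\Sigma_n$. Property (a) follows from Section 2.4. Property (b) is the conclusion of the last inductive step, since $L_n$ represents $S$.

For (c), start with the weak filling $Z$ of $Y_\Gamma$ from Proposition 4.2(b). The pullback of the contact structure of $Q_{j+1}$ to
$$(Y_\Gamma\times\Sigma_3\times\dots\times\Sigma_j)\times\Sigma_{j+1}$$
is fibered over $\Sigma_{j+1}$. Applying Lemma 2.5 successively, we get a weak filling $Z\times B$ of $Y_\Gamma\times B$ with a product symplectic form. Its class restricts to $u$ on $Y_\Gamma\times\mathrm{pt}$, and its first Chern class is pulled back from $B$ because $c_1(Z)=0$. $\square$

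## 6. The tight–overtwisted dichotomy. Discussion

### Contact homology

The tight and the overtwisted members of our family are not distinguished by contact homology.

**Proposition 6.1.** *For every word $w$, a single surgery along an isotropic circle turns $(M_w,\xi_w)$ into an overtwisted manifold. In particular, the contact homology of $\xi_w$ vanishes.*

*Proof.* Perform surgery along a circle representing $w$, chosen outside $N_D$ and away from the other surgeries. The result is $V'(x_w)$, where $V'$ is obtained from $V$ by this surgery. In $\pi_2(V')$ we have $w\cdot e=e$, so $x_w=S$. Hence $V'(x_w)$ is overtwisted, as in Section 3.3.

Overtwisted manifolds have vanishing contact homology [BvK, CMP]. The trace of the surgery induces a unital algebra map from the contact homology of $V'(x_w)$ to that of $M_w$ [Pa]. The latter therefore vanishes too. $\square$

The proof of tightness in Section 3.4 thus does not rest on a single filling of $M_w$. It uses a different weak filling for each compact part of an infinite covering. Corollary 1.2(c) shows that this cannot be replaced, for all $w$, by any finite certificate that an algorithm can check.

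### Simply connected manifolds

Our structures are tight because $S$ survives in the real homology of a covering, and overtwisted because $S$ is null-homotopic. In a simply connected manifold both conditions are decidable. We do not know whether tightness is decidable on $S^{2n+1}$.

### Dimension five

Sections 4 and 3.4 have five-dimensional versions, but Section 3.3 does not. In dimension five a $2$-sphere is Legendrian, and its homotopy class no longer determines the surgery. We do not know whether tightness is decidable for contact $5$-manifolds.

## References

[AZ] R. Avdek and Z. Zhou, *Bourgeois' contact manifolds are tight*, arXiv:2404.16311.

[BEM] M. S. Borman, Y. Eliashberg and E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. 215 (2015).

[Bo] F. Bourgeois, *Odd dimensional tori are contact manifolds*, Int. Math. Res. Not. (2002).

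[BvK] F. Bourgeois and O. van Koert, *Contact homology of left-handed stabilizations and plumbing of open books*, Commun. Contemp. Math. 12 (2010).

[BGMZ] J. Bowden, F. Gironella, A. Moreno and Z. Zhou, *Tight contact structures without symplectic fillings are everywhere*, arXiv:2211.03680.

[CMP] R. Casals, E. Murphy and F. Presas, *Geometric criteria for overtwistedness*, J. Amer. Math. Soc. 32 (2019).

[CDvK] R. Chiang, F. Ding and O. van Koert, *Non-fillable invariant contact structures on principal circle bundles and left-handed twists*, Internat. J. Math. 27 (2016).

[CE] K. Cieliebak and Y. Eliashberg, *From Stein to Weinstein and Back*, Amer. Math. Soc., 2012.

[CGH] V. Colin, E. Giroux and K. Honda, *Finitude homotopique et isotopique des structures de contact tendues*, Publ. Math. IHÉS 109 (2009).

[El] Y. Eliashberg, *Classification of overtwisted contact structures on 3-manifolds*, Invent. Math. 98 (1989).

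[Gi] F. Gironella, *On some examples and constructions of contact manifolds*, Math. Ann. 376 (2020).

[Gx] E. Giroux, *Structures de contact sur les variétés fibrées en cercles au-dessus d'une surface*, Comment. Math. Helv. 76 (2001).

[Hu] Y. Huang, *On plastikstufe, bordered Legendrian open book and overtwisted contact structures*, J. Topol. 10 (2017).

[vK] O. van Koert, *Lecture notes on stabilization of contact open books*, Münster J. Math. 10 (2017).

[Le] E. Lerman, *Contact fiber bundles*, J. Geom. Phys. 49 (2004).

[MNW] P. Massot, K. Niederkrüger and C. Wendl, *Weak and strong fillability of higher dimensional contact manifolds*, Invent. Math. 192 (2013).

[Mc] M. McLean, *Computability and the growth rate of symplectic homology*, arXiv:1109.4466.

[Mi] K. A. Mihailova, *The occurrence problem for direct products of groups*, Dokl. Akad. Nauk SSSR 119 (1958).

[Ni] K. Niederkrüger, *The plastikstufe – a generalization of the overtwisted disk to higher dimensions*, Algebr. Geom. Topol. 6 (2006).

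[NP] K. Niederkrüger and F. Presas, *Some remarks on the size of tubular neighborhoods in contact topology and fillability*, Geom. Topol. 14 (2010).

[Pa] J. Pardon, *Contact homology and virtual fundamental cycles*, J. Amer. Math. Soc. 32 (2019).

[S1] P. Seidel, *Lectures on four-dimensional Dehn twists*, in Symplectic 4-Manifolds and Algebraic Surfaces, Lecture Notes in Math. 1938, Springer, 2008.

[S2] P. Seidel, *A biased view of symplectic cohomology*, Current Developments in Mathematics 2006, Int. Press, 2008.

[St] J. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983).

[W1] A. Wand, *Detecting tightness via open book decompositions*, Geom. Topol. Monogr. 19 (2015).

[W2] A. Wand, *Tightness is preserved by Legendrian surgery*, Ann. of Math. 182 (2015).
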